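\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Observation}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title[The half-filled Hubbard model]{Absence of first-order transitions in the half-filled Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The half-filled Hubbard model on $\Z^d$ is expected to order antiferromagnetically when $d\geq 3$, and its paramagnetic dynamical mean-field approximation has a first-order Mott transition. We will prove that the model itself has no first-order transition: in every dimension, at every positive temperature and for every non-zero coupling $U$, the pressure is continuously differentiable in the temperature and in $U$. For $U>0$ all periodic equilibrium states therefore have the same energy, entropy and double occupancy, whether or not the spin symmetry is broken. To prove this we will show that the Lee--Yang property in a staggered field survives, to first order, a weakening of the exchange interaction, and combine this with the action of $SU(2)$ on the simplex of equilibrium states.
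\end{abstract}

\maketitle

\section{Introduction}

Much of the phase diagram of the Hubbard model is known only from approximations, even at half filling on $\Z^d$; see \cite{L2} for a survey of the rigorous theory and its problems. One long-standing question is whether the half-filled model has a first-order transition. Dynamical mean-field theory predicts a jump of the double occupancy between a metal and a Mott insulator when magnetic order is suppressed \cite{GKKR}. When magnetic order is allowed, one can ask whether such a jump separates the weakly and the strongly coupled antiferromagnet, and whether the onset of order carries a latent heat. Numerical work points to a smooth crossover between the two antiferromagnets, e.g.\ \cite{PZ} and \cite{FSCST}. The purpose of this article is to answer the question at all positive temperatures and in all dimensions.

We will consider nearest neighbour hopping on $\Z^d$ at the particle--hole symmetric chemical potential. Expansions show that the pressure is analytic when the temperature is high compared with the hopping or with the effective exchange \cite{U}. Recently Rayudu, Misawa, Zhao and Takahashi proved a Lee--Yang theorem for the model \cite{RMZT}, which gives analyticity in a non-zero staggered field; see also \cite{Mi}. This leaves open what happens in zero field, where phases can coexist. Our main theorem, Theorem \ref{tmain}, states that the zero-field pressure is continuously differentiable in the hopping and the repulsion, and hence in the temperature. We know of no earlier result of this kind for $d\geq2$ outside the range of expansions. For the Ising model the corresponding statement is known, see \cite{Ra} and the references there, but its proofs use Griffiths' inequalities and random currents, which are not available here.

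If two equilibrium states had different energies, analyticity in the staggered field would produce a family of equilibrium states along which the staggered magnetisation falls continuously below its maximal value. To exclude such a family we enlarge the class of perturbations to which the Lee--Yang theorem applies. An operator identity expresses the exchange energy through charge fluctuations, so that a negative exchange term can be simulated by imaginary charge fields with suitably chosen signs. Random transverse fields provide a second new perturbation. Using spin rotations we then combine these into a perturbation which has no effect in a strong field but would favour a reduced magnetisation in a weak one, and this contradicts analyticity.

\section{Notation and setting}

\subsection{The Hubbard model.}
Fix $d\geq1$ and $t,U>0$. Let $\Lambda=(\Z/L\Z)^d$ with $L$ large and even, and set $V=L^d$. Let $c_{x\sigma}$, $x\in\Lambda$, $\sigma\in\{\uparrow,\downarrow\}$, be the annihilation operators on the fermionic Fock space, and let $n_x=\sum_\sigma c^*_{x\sigma}c_{x\sigma}$. We set
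$$
K=\sum_{x}\sum_{y\sim x}\sum_\sigma c^*_{x\sigma}c_{y\sigma},\qquad D_x=(n_x-1)^2,\qquad D=\sum_xD_x,\qquad H=-tK+\frac U2D .
$$
Up to a constant $\frac U2D_x$ equals $U(n_{x\uparrow}-\frac12)(n_{x\downarrow}-\frac12)$, so this is the half-filled model. The inverse temperature is absorbed in $t$ and $U$. We write $Z=\tr e^{-H}$, and the pressure is the convex function
$$
p(t,U)=\lim_{L\to\infty}V^{-1}\log Z .
$$

We will study perturbations of a small size $s>0$, and we always let $L\to\infty$ before $s\to0$. The symbol $o(1)$ refers to this iterated limit, and ``for small $s$'' means for all sufficiently small $s$ and all $L\geq L(s)$. Both are uniform in any site-dependent signs or bounded fields that occur. The letter $C$ denotes constants that are independent of $s$ and $L$.

\subsection{Spin and pseudospin.}
To each site $x$ we attach two orthogonal orbitals, one on each sublattice:
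$$
c_{x,0,\sigma}=c_{x\sigma},\qquad c_{x,1,\sigma}=(2d)^{-1/2}\sum_{y\sim x}c_{y\sigma}.
$$
Set $\epsilon_{x,j}=(-1)^{j+x_1+\dots+x_d}$ and let $\tau^1,\tau^2,\tau^3$ be the Pauli matrices. The staggered spin $S_{x,j}$ and the pseudospin $\eta_{x,j}$ are the vectors of self-adjoint operators given by
$$
S^a_{x,j}=\epsilon_{x,j}\sum_{\sigma,\sigma'}c^*_{x,j,\sigma}\tau^a_{\sigma\sigma'}c_{x,j,\sigma'},
$$
$$
\eta^1_{x,j}+i\eta^2_{x,j}=2\epsilon_{x,j}c^*_{x,j,\uparrow}c^*_{x,j,\downarrow},\qquad
\eta^3_{x,j}=\sum_\sigma c^*_{x,j,\sigma}c_{x,j,\sigma}-1 .
$$
Then $(\eta^a_{x,0})^2=D_x$, and $(u\cdot S_{x,0})^2=1-D_x$ for every unit vector $u$. The spin rotations fix $K$ and $D$ and rotate all the $S_{x,j}$. The pseudospin rotations, which are generated by $\sum_x\eta_{x,0}$, fix $K$, $D$ and the $S_{x,j}$ and rotate all the $\eta_{x,j}$. For $b\in\R^3$ and unit vectors $u$ we set
$$
N(b)=\sum_xb\cdot S_{x,0},\qquad Q(u)=\sum_x(u\cdot S_{x,0})(u\cdot S_{x,1}),\qquad E=\sum_xS_{x,0}\cdot S_{x,1}.
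$$
We call $E=Q(e_1)+Q(e_2)+Q(e_3)$ the \emph{exchange energy}.

\subsection{Equilibrium states.}
By a \emph{potential} we mean a $2\Z^d$-periodic sum of even self-adjoint operators of bounded range, such as $K$, $D$, $N(b)$ or $Q(u)$. For a $2\Z^d$-periodic state $\omega$ of the infinite system and a potential $A$ we let $\omega(A)$ denote the mean value per site. The \emph{equilibrium states} are the $2\Z^d$-periodic states that maximise the mean entropy minus $\omega(H)$. The maximum is $p(t,U)$, and the maximisers are the tangent functionals of the pressure, see \cite{AM}. They form a simplex $\Delta$ which contains the ergodic components of its elements. We set
$$
\Phi(A)=\max_{\omega\in\Delta}\omega(A),\qquad F(A)=\{\omega\in\Delta \mid \omega(A)=\Phi(A)\}.
$$
The description by tangent functionals gives
\begin{equation}\label{efirst}
\log\tr e^{-H+sA}=\log Z+sV\big(\Phi(A)+o(1)\big),
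\end{equation}
and it shows that every limit point of the Gibbs states of $H-sA$ lies in the face $F(A)$. By compactness of $\Delta$,
\begin{equation}\label{eface}
\lim_{r\to\infty}\big(\Phi(A+rB)-r\Phi(B)\big)=\max_{\omega\in F(B)}\omega(A).
\end{equation}
Suppose that $A$ is a sum of uniformly bounded even self-adjoint terms of bounded range which need not be periodic. Using the restriction $\omega^\Lambda$ of $\omega\in\Delta$ to a box as a trial state, we get
\begin{equation}\label{etrial}
\log\tr e^{-H+sA}\geq\log Z+s\,\omega^\Lambda(A)-o(1)sV .
\end{equation}
All of this also applies to $k$ non-interacting copies of the system, whose simplex we denote by $\Delta_k$. Marginals of equilibrium states are equilibrium states, by subadditivity of the entropy.

The \emph{magnetisation} of $\omega\in\Delta$ is the vector $m(\omega)$ with $b\cdot m(\omega)=\omega(N(b))$. The spontaneous staggered magnetisation is $M=\Phi(N(e_1))$. By rotation invariance $|m(\omega)|\leq M$ on $\Delta$.

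\subsection{Interactions.}
An \emph{interaction} is a family $A=(A_X)_{\emptyset\neq X\subseteq\Lambda}$ of even operators, with $A_X$ supported in $X$. We use the same letter for its sum, call it self-adjoint if all its terms are, and set
$$
|A|=\max_x\sum_{X\ni x}e^{2|X|}\|A_X\| .
$$
If $B$ is even and supported in $X$, the estimate in the proof of Theorem 6.2.4 in \cite{BR} gives
\begin{equation}\label{ecomm}
\big\|[A_k,[\cdots[A_1,B]\cdots]]\big\|\leq k!\,e^{2|X|}\|B\|\,|A_1|\cdots|A_k| .
\end{equation}
Hence conjugation by $e^{A_1}\cdots e^{A_k}$ increases $\|B\|$ by a factor of at most $2e^{2|X|}$ when $\sum_i|A_i|\leq\frac12$. We write $B(\delta)=e^{\delta H}Be^{-\delta H}$. For a local $B$ and small $|\delta|$, the power series of $B(\delta)$ converges in the norm $|\cdot|$, uniformly in $L$.

\subsection{Spin reflection positivity.}\label{ssrp}
We will need the following form of Lieb's spin reflection positivity \cite{L1}. Let $\mathfrak F$ be the spinless Fock space, with number operator $\mathcal N$. Represent $c_{x\uparrow}$ as $c_x\otimes1$ and $\epsilon_{x,0}c^*_{x\downarrow}$ as $(-1)^{\mathcal N}\otimes c_x$ on $\mathfrak F\otimes\mathfrak F$, and conjugate by $(-1)^{\mathcal N(\mathcal N-1)/2}\otimes1$. Then $K=K_0\otimes1+1\otimes K_0$ with $K_0$ real, and
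$$
\eta^3_{x,0}=c_x^*c_x\otimes1-1\otimes c_x^*c_x,\qquad S^1_{x,j}+iS^2_{x,j}=2\,c^*_{x,j}\otimes c^*_{x,j}.
$$
Let $\mathcal C$ be the closed convex cone generated by the operators $A\otimes\overline A$. It is closed under products, and the trace is non-negative on it. It contains $S^1_{x,j}\pm iS^2_{x,j}$, and it contains $e^{\theta K}$ and $e^{i\theta\eta^3_{x,0}}$ for real $\theta$. For $\theta\geq0$ it also contains $e^{-\theta D_x}$, which is a Gaussian average of the operators $e^{i\theta'\eta^3_{x,0}}$.

Replacing $\eta^3_{x,0}$ by $\eta^3_{x,0}-h_x/U$ with $h_x$ real only inserts phases in these averages. Trotter's formula therefore gives the inequality of Kubo and Kishi \cite{KK}:
\begin{equation}\label{ekk}
\tr e^{-H+\sum_xh_x\eta^3_{x,0}}\leq Z\,e^{\sum_xh_x^2/2U}.
\end{equation}

\section{Small perturbations of the Gibbs state}

Our perturbations will be products of exponentials inserted in the trace. The purpose of this section is to show that, to first order in $s$, such products can be handled by formal expansion.

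A \emph{word} is a product $\Pi=\prod_{i=1}^k\exp(s^{p_i}A_i)$ with $p_i\in\{\frac12,1\}$, where $k$ and the norms $|A_i|$ are bounded independently of $s$ and $L$. The terms may depend on independent random variables $(\xi_x)_{x\in\Lambda}$, as long as $A_{i,X}$ only depends on those with $x\in X$. Expand the exponentials and split each monomial into the connected components formed by overlapping supports. Even operators with disjoint supports commute, so
\begin{equation}\label{epoly}
\E\,\Pi=\sum_{\{X_1,\dots,X_n\}}w(X_1)\cdots w(X_n).
\end{equation}
Here the sum is over families of disjoint sets, and $w(X)$ is the expected sum of the connected monomials with support $X$. Put $\|w\|_*=\max_x\sum_{X\ni x}2^{|X|}\|w(X)\|$. By the usual tree estimate for clusters, see Chapter 5 of \cite{FV}, the monomials of degree $n$ contribute at most $(C\sum_is^{p_i}|A_i|)^n$ to this norm. Thus
$$
w=\sqrt s\,w_1+s\,w_2+O(s^{3/2}).
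$$
We call $w_1$ and $w_2$ the first and the second \emph{weight} of the word.

\begin{lemma}\label{lword}
Let $\varepsilon>0$. Let $\Pi$ be a word such that $\E\,\Pi$ is self-adjoint for all values of $s$ when the $A_i$ are held fixed, and let $\Xi$ be a non-random word. Assume that $\Pi$ and $\Xi^*\Xi$ have the same first weight, and that their second weights differ by at most $\varepsilon$ in $\|\cdot\|_*$. Then for small $s$
$$
e^{-3\varepsilon sV}\,\Xi^*\Xi\leq\E\,\Pi\leq e^{3\varepsilon sV}\,\Xi^*\Xi .
$$
\end{lemma}

\begin{proof}
Apply \eqref{epoly} to the word $(\Xi^*)^{-1}\Pi\,\Xi^{-1}$. Its two weights are determined by those of the three factors, and they vanish if $\Pi$ is replaced by $\Xi^*\Xi$. Hence $\rho:=\|w\|_*\leq\frac32\varepsilon s\leq\frac12$ for small $s$. We now use Dobrushin's induction \cite{Do}. Let $\Theta_Y$ be the sum \eqref{epoly} restricted to subsets of $Y$. For $x\in Y$ we have
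$$
\Theta_Y=\Theta_{Y\setminus x}+\sum_{x\in X\subseteq Y}w(X)\,\Theta_{Y\setminus X}.
$$
We claim that $\|\Theta_Y\Theta_{Y\setminus x}^{-1}-1\|\leq\rho$. If this holds for all smaller sets, then $\|\Theta_{Y\setminus X}\Theta_{Y\setminus x}^{-1}\|\leq2^{|X|-1}$, and the claim for $Y$ follows. So $\|\Theta_\Lambda^{\pm1}\|\leq(1-\rho)^{-V}\leq e^{3\varepsilon sV}$. The operator $\Theta_\Lambda$ stays self-adjoint and invertible as $s$ decreases to $0$, where it equals $1$. Hence it is positive, and the Lemma follows.
\end{proof}

\begin{lemma}\label{lgt}
If $H'$ and $B$ are self-adjoint interactions and $|B|\leq\frac12$, then
$$
\tr e^{-H'+B}\leq\tr\big(e^{-H'}e^B\big)\leq e^{2|H'||B|^2V}\tr e^{-H'+B}.
$$
\end{lemma}

\begin{proof}
The first inequality is the Golden--Thompson inequality. The operator $e^Be^{-H'}$ is the time-ordered exponential of $A_\theta=B-e^{\theta B}H'e^{-\theta B}$, $0\leq\theta\leq1$, so it is the limit of $\prod_je^{A_{j/n}/n}$. Since $[B,H']$ is skew-adjoint, \eqref{ecomm} shows that the self-adjoint part $\re A_\theta$ is within $2|H'||B|^2V$ of $B-H'$. Now use H\"older's inequality for the Schatten norms and the inequality $\|e^A\|_n\leq\|e^{\re A}\|_n$, cf.\ Theorem IX.3.1 in \cite{Bh}.
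\end{proof}

Let $A$ and $B$ be self-adjoint interactions of bounded norm. If $\Pi$ is a word with $\E\,\Pi$ self-adjoint as in Lemma \ref{lword}, and its weights are $w_1=0$ and $w_2=B$, the two Lemmas give
\begin{equation}\label{ekick}
\log\tr\big(e^{-H+sA}\,\E\,\Pi\big)=\log\tr e^{-H+s(A+B)}+o(1)sV .
\end{equation}

We also need a way to say that an observable has no frozen random pattern.

\begin{defn}
An even local operator $P$ is \emph{null} on a face $F$ of $\Delta$ if $\nu(P\otimes Y)=0$ for every even local $Y$ and every $\nu\in\Delta_2$ whose first marginal lies in $F$.
\end{defn}

Taking $Y=1$ shows that $\omega(P)=0$ for all $\omega\in F$ in this case.

\begin{lemma}\label{ladapt}
Let $B$ be a potential, and let $P_x$, $x\in2\Z^d$, be the translates of an even self-adjoint local operator $P$. Assume that
$$
\log\tr e^{-H+s(B+\sum_xh_xP_x)}\leq\log Z+sV(\theta+o(1))
$$
for all real $h_x$ with $|h_x|\leq\kappa$. Then for every even self-adjoint local $Y$ there is a constant $c_Y>0$, depending only on $Y$, such that
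$$
\nu(B\otimes1)+c_Y\kappa\,|\nu(P\otimes Y)|\leq\theta\qquad\text{for all }\nu\in\Delta_2 .
$$
\end{lemma}

\begin{proof}
We can assume that $\|Y\|\leq1$. Take an even $n$ such that the translates $Y_x$, $x\in n\Z^d$, have disjoint supports, and let $n$ divide $L$. By the Golden--Thompson inequality the trace of
$$
\exp\Big(-1\otimes H+(sB-H)\otimes1\pm s\kappa\sum_{x\in n\Z^d}P_x\otimes Y_x\Big)
$$
can only increase when the factor $1\otimes e^{-H}$ is split off. Diagonalising the commuting operators $Y_x$ then bounds it by $Z^2e^{sV(\theta+o(1))}$. Comparing with \eqref{etrial} for two copies gives the statement with $c_Y=n^{-d}$.
\end{proof}

\begin{lemma}\label{lnull}
The operators $\eta^a_{x,0}$, and the operators $[H,A]$ with $A$ even and local, are null on $\Delta$.
\end{lemma}

\begin{proof}
It suffices to verify the assumption of Lemma \ref{ladapt} with $B=0$ and $\theta=0$. For $\eta^a_{x,0}$ it follows from \eqref{ekk} and pseudospin symmetry. For $P=i[H,A]$ with $A$ self-adjoint, it follows because conjugation by the unitary $e^{is\sum h_xA_x}$ takes $H$ to $H-s\sum h_xP_x+O(s^2V)$.
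\end{proof}

\section{Zeros in the staggered field}

In this section we fix a unit vector $\ell$. We need the Lee--Yang theorem of \cite{RMZT} for products of exponentials with complex coefficients, so we include a proof. Its first step is the semigroup argument used for the sign problem in \cite{WLITH} and \cite{We}, and its second step is a special case of the method of Lieb and Sokal \cite{LS}.

Let $\mathfrak K$ be the span of the $c_{x\sigma}$ and $c^*_{x\sigma}$ with the trace inner product. Let $\mathfrak q$ be the space of traceless quadratic operators, i.e.\ the span of $[\mathfrak K,\mathfrak K]$. For $A\in\mathfrak q$ let $\hat A$ be the restriction of $[A,\cdot\,]$ to $\mathfrak K$. Then $J=\widehat{N(\ell)}$ is a self-adjoint unitary, and we consider the open convex cone
$$
\mathcal T=\{A\in\mathfrak q \mid \re(J\hat A)>0\}.
$$
We have $\re(J\hat A)=0$ when $A$ is a real linear combination of $K$, the operators $u\cdot S_{x,j}$ with $u\perp\ell$, and the operators $i\eta^a_{x,j}$. Indeed, for the first two kinds $\hat A$ is self-adjoint and anticommutes with $J$, and for the third it is skew-adjoint and commutes with $J$.

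Let $\mathcal S_\ell$ be the closed subsemigroup of the invertible operators generated by
\begin{itemize}
\item the non-zero scalars and the $e^A$ with $A\in\overline{\mathcal T}$,
\item the $e^{\theta B^2}$ with $\theta\geq0$ and $B\in\overline{\mathcal T}$ self-adjoint with spectrum $\{-1,0,1\}$.
\end{itemize}
For $\theta\geq0$ it contains $e^{-\theta D_x}$, since $1-D_x=(\ell\cdot S_{x,0})^2$. It also contains $e^{\theta Q(\ell)}$. To see this, quantise the spin along $\ell$ and write each $\ell\cdot S_{x,j}$ as a sum of two operators $\pm(c^*c-\frac12)\in\overline{\mathcal T}$. A product $ll'$ of two of these for orthogonal modes equals $\frac12(l+l')^2-\frac14$, and Trotter's formula does the rest.

\begin{thm}\label{tly}
If $X\in\mathcal S_\ell$ and $A\in\mathcal T$, then $\tr(Xe^A)\neq0$. If $H'$ is self-adjoint and $e^{-\theta H'}\in\mathcal S_\ell$ for all $\theta\geq0$, then also $\tr e^{-H'+A}\neq0$.
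\end{thm}

\begin{proof}
Suppose first that $Xe^A=\prod_ie^{A_i}$ with all $A_i\in\overline{\mathcal T}$, and set $\gamma=\prod_ie^{\hat A_i}$. The character formula for the spin representation reads $(\tr Xe^A)^2=\det(1+\gamma)$. Differentiating $(e^{\theta\hat A_i})^*Je^{\theta\hat A_i}$ in $\theta$ shows that $\gamma^*J\gamma-J>0$. Hence $-1$ is not an eigenvalue of $\gamma$.

The operators $e^A$, $A\in\mathcal T$, span the even algebra. So $A\mapsto\tr(Xe^A)$ is not identically zero when $X\neq0$ is even, and by Hurwitz's theorem it is enough to treat finite products of generators. We use induction on the number of factors $e^{\theta B^2}$. If $X=X_1e^{\theta B^2}X_2$, the induction hypothesis gives
$$
\tr(X_1z^BX_2e^A)=\alpha z+\alpha'+\alpha''z^{-1}\neq0\qquad\text{for }|z|\geq1 .
$$
Dividing by $z$ and letting $z\to\infty$, Hurwitz's theorem in the variable $A$ shows that $\alpha\neq0$. So there are two roots $z_1,z_2$, and both lie in the open unit disc. We have
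$$
\tr(Xe^A)=\alpha\big((1+z_1z_2)e^\theta-z_1-z_2\big).
$$
If this vanished, the two numbers $(1-z_i)/(1+z_i)$ would have the product $(1-e^\theta)/(1+e^\theta)\leq0$. This is impossible, because both have positive real part. The last statement follows from Trotter's formula and Hurwitz's theorem.
\end{proof}

The next Lemma turns the absence of zeros into bounds that do not depend on $X$.

\begin{lemma}\label{lbound}
Let $\Psi(A)$ be one of the two functions in Theorem \ref{tly}, and let $f(A)=(sV)^{-1}\log\Psi(sA)$ on $\mathcal T$. Assume that $|\re f(2N(\ell))-\re f(N(\ell))|\leq2$. For every $R\geq1$ there is a constant $C_R$, depending only on $R$, such that
$$
|\partial_B\partial_{B'}f(A)|\leq C_R\|\hat B\|\,\|\hat B'\|
$$
for all $B,B'\in\mathfrak q$ and all $A$ with $\re(J\hat A)\geq1/R$ and $\|\hat A\|\leq R$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of $P\in\mathfrak q$ for which $J\hat P$ is self-adjoint and $\frac12\leq J\hat P\leq\frac32$. For $P\in\mathcal P$ the matrix $\hat P$ is diagonalisable with real spectrum. Hence $P$ is similar to a self-adjoint operator of norm at most $\frac32V$. For $A\in\mathcal T$ the function $z\mapsto\Psi(s(A+zP))$ is therefore entire of exponential type at most $\frac32sV$ and bounded on the imaginary axis. Such a function is a constant times $e^{az}\lim_{r\to\infty}\prod_{|z_j|<r}(1-z/z_j)$ with $a$ real and $|a|\leq\frac32sV$; see Lectures 16--18 in \cite{Le}. All its zeros have $\re z_j<0$, so
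$$
h_P=2+\re\partial_Pf
$$
is a positive pluriharmonic function on $\mathcal T$.

By assumption $h_{N(\ell)}\leq4$ at some point between $N(\ell)$ and $2N(\ell)$. Since $h_P+h_{2N(\ell)-P}=2h_{N(\ell)}$, all the $h_P$ are at most $8$ at that point. Harnack's inequality along a segment then bounds them, in terms of $R$ only, on the ball of radius $1/2R$ about $A$. The Borel--Carath\'eodory and Cauchy inequalities now bound $\partial_B\partial_Pf(A)$.

Finally, conjugation by $e^{i\pi N(\ell)/2}$ acts on $\mathfrak K$ as $iJ$, so the space $\{J\hat A\mid A\in\mathfrak q\}$ is closed under adjoints. Hence every $B'$ is a linear combination of three elements of $\mathcal P$ with coefficients $O(\|\hat B'\|)$.
\end{proof}

\section{The exchange energy and charge fluctuations}

The semigroup $\mathcal S_\ell$ only provides spin interactions of one sign. The purpose of this section is to show that $-E$ can be used as well. The reason is the following identity.

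\begin{lemma}\label{lid}
For every $x$ we have
$$
\sum_{a=1}^3[H,\eta^a_{x,0}]^2=-2dt^2\big(3+3\,S_{x,0}\cdot S_{x,1}+\eta_{x,0}\cdot\eta_{x,1}\big).
$$
Furthermore $\sum_x[[H,\eta^a_{x,0}],\eta^a_{x,0}]=-2tK$ for each $a$.
\end{lemma}

\begin{proof}
We drop the index $x$. We have $[H,\eta^3_0]=-it\sqrt{2d}\,(I_\uparrow+I_\downarrow)$, where $I_\sigma=i(c^*_{0,\sigma}c_{1,\sigma}-c^*_{1,\sigma}c_{0,\sigma})$. The anticommutation relations give
\begin{align*}
I_\uparrow^2+I_\downarrow^2&=1+S^3_0S^3_1-\eta^3_0\eta^3_1,\\
2I_\uparrow I_\downarrow&=S^1_0S^1_1+S^2_0S^2_1+\eta^1_0\eta^1_1+\eta^2_0\eta^2_1 .
\end{align*}
So $[H,\eta^a_0]^2=-2dt^2(1+S_0\cdot S_1+\eta_0\cdot\eta_1-2\eta^a_0\eta^a_1)$ for $a=3$, and by pseudospin symmetry for all $a$. Now sum over $a$. The double commutator is the part of $-tK$ on the bonds at $x$, which gives the second formula.
\end{proof}

\begin{defn}
A potential is \emph{$\ell$-admissible} if it has the form $\lambda Q(\ell)-\gamma E+T$, where $\lambda,\gamma\geq0$ and $T$ is a real linear combination of a constant, $K$, $D$ and potentials $\sum_xu\cdot S_{x,j}$ with $u\perp\ell$. A \emph{field of size $\kappa$} is an operator $\sum_{x,j}h_{x,j}\cdot S_{x,j}$ with $h_{x,j}\in\R^3$ and $|h_{x,j}|\leq\kappa$.
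\end{defn}

Let $u\perp\ell$, and let $G_x$ be a real linear combination of $1$, $u\cdot S_{x,0}$ and $u\cdot S_{x,1}$ with coefficients that do not depend on $x$. Given potentials $A_0,A_1$ and signs $g\in\{\pm1\}^\Lambda$ we set
\begin{equation}\label{ezg}
Z_g(B)=\tr\big(e^{-H+sA_0}\,\Xi_g^*\,e^{sB}\,\Xi_g\big),\qquad\Xi_g=e^{sA_1/2}e^{\frac12\sqrt s\sum_xg_xG_x}.
\end{equation}

\begin{prop}\label{pcharge}
Let $A$ be $\ell$-admissible, and let $\varepsilon,\kappa>0$ and $r\in\mathbb N$. There are potentials $A_0$ and $A_1$, with $|\omega(A_0+A_1-A)|\leq\varepsilon$ on $\Delta$, such that the following holds for small $s$. For all signs $g$ and all fields $B_1,\dots,B_r$ of size $\kappa$ there is an $X\in\mathcal S_\ell$ with
$$
\big|\log|\tr(Xe^{sB_i})|-\log Z_g(B_i)\big|\leq\varepsilon sV,\qquad i=1,\dots,r .
$$
\end{prop}

\begin{proof}
Write $A=\lambda Q(\ell)-\gamma E+T$. For a small $\delta>0$ define $\alpha\geq0$ and $\mu$ by
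$$
12dt^2\alpha^2\delta^2=\gamma,\qquad\mu=-2dt^2\alpha\delta^2 .
$$
Then $\alpha=O(1/\delta)$, $\mu=O(\delta)$ and $\alpha\mu=-\gamma/6$. In sums over $x$ and $a$ we abbreviate $\eta=\eta^a_{x,0}$ and $\eta'=\eta^a_{x,1}$. Consider the interaction
\begin{align*}
\Upsilon=-\sum_{x,a}\Big(&\frac{\alpha^2}2\big(\eta(\delta)^2+\eta(-\delta)^2\big)+\alpha^2\eta(\delta)\eta(-\delta)\\
&+\alpha\mu\big(\eta(\delta)\eta'+\eta'\eta(-\delta)\big)+\frac{\mu^2}2\eta'^2\Big).
\end{align*}
Every $\omega\in\Delta$ vanishes on commutators with $H$, by Lemma \ref{lnull}. Hence $\omega(\eta(\pm\delta)^2)=\omega(D_x)$ and
$$
\omega\big(\eta(\delta)\eta(-\delta)\big)=\omega(D_x)+\delta\,\omega\big([[H,\eta],\eta]\big)-2\delta^2\omega\big([H,\eta]^2\big)+O(\delta^3).
$$
When we insert Lemma \ref{lid}, the terms $\eta_{x,0}\cdot\eta_{x,1}$ cancel by the choice of $\mu$. So there is a real linear combination $T_\delta$ of a constant, $K$ and $D$ such that
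$$
\omega(\Upsilon)=\omega(T_\delta-\gamma E)+O(\delta)\qquad\text{uniformly on }\Delta .
$$
We set $A_0=T-T_\delta$ and $A_1=\lambda Q(\ell)+\Upsilon'$, where $\Upsilon'$ is obtained from $\Upsilon$ by truncating the power series of $\eta(\pm\delta)$. We choose $\delta$ first and the order of truncation afterwards. Then $A_0+A_1-A$ is as small on $\Delta$ as we wish.

Let $H_s=H-sA_0$. Since $U>0$, we have $e^{-\theta H_s}\in\mathcal S_\ell$ for all $\theta\geq0$ when $s$ is small. For independent uniform signs $\xi=(\xi_{x,a})$ set
\begin{align*}
Y_\xi={}&e^{s\lambda Q(\ell)/2}\,e^{\frac12\sqrt s\sum g_xG_x}\exp\Big(\frac i2\sqrt s\,\mu\sum_{x,a}\xi_{x,a}\eta'\Big)\\
&\times\exp\Big(i\sqrt s\,\alpha\sum_{x,a}\xi_{x,a}e^{-\delta H_s}\eta\,e^{\delta H_s}\Big),
\end{align*}
and
$$
\zeta_i(\xi)=\tr\big(e^{-H_s}Y_{-\xi}^*\,e^{sB_i}\,Y_\xi\big)\big/Z_g(B_i).
$$
Notice that $\zeta_i(-\xi)=\overline{\zeta_i(\xi)}$. In the trace the two outer factors $e^{\delta H_s}$ combine with $e^{-H_s}$ to $e^{-(1-2\delta)H_s}$. The numerator is therefore $\tr(Xe^{sB_i})$ for an $X\in\mathcal S_\ell$ which depends on $\xi$ but not on $i$. It remains to find one $\xi$ for which all the $|\log|\zeta_i(\xi)||$ are at most $\varepsilon sV$.

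Put $n=\varepsilon sV/3r$. We claim that for $k\leq2r$, all indices $i_l$ and all signs $\iota_l$,
\begin{equation}\label{emom}
e^{-n}\leq\E\prod_{l=1}^k\zeta_{i_l}(\iota_l\xi)\leq e^{n}.
\end{equation}
To prove this we work with $k$ copies of the system. Consider the word $\Pi=\bigotimes_lY^*_{-\iota_l\xi}e^{sB_{i_l}}Y_{\iota_l\xi}$, and set $\Xi=\bigotimes_le^{sB_{i_l}/2}\Xi_g$. The signs $\xi$ contribute nothing to the first weight of $\Pi$. To the second weight they contribute, up to $O(s)$, one $\Upsilon$ in each copy and the coupling
$$
R=-\sum_{l<l'}\iota_l\iota_{l'}\sum_{x,a}\chi^{(l)}_{x,a}\chi^{(l')}_{x,a},\qquad\chi_{x,a}=\alpha\big(\eta(\delta)+\eta(-\delta)\big)+\mu\eta' .
$$
By Lemma \ref{lnull} only the terms $\mu^2\eta'\otimes\eta'$ can have a non-zero expectation on $\Delta_k$. Hence $|\nu(R)|\leq2k^2\mu^2$ for $\nu\in\Delta_k$. Given $\varepsilon'>0$, we can thus choose $\delta$ and the truncation so that the truncated coupling $R'$ satisfies $|\nu(R')|\leq\varepsilon'$ on $\Delta_k$, and so that Lemma \ref{lword} applies to $\Pi$ and $e^{sR'/2}\Xi$ with the constant $\varepsilon'$. The logarithm of the moment in \eqref{emom} is then within $3\varepsilon'sV$ of $\varphi(s)$, where
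$$
\varphi(\theta)=\log\frac{\tr\big((e^{-H_s})^{\otimes k}\,\Xi^*e^{\theta R'}\Xi\big)}{\tr\big((e^{-H_s})^{\otimes k}\,\Xi^*\Xi\big)} .
$$

For small $\theta>0$, \eqref{ecomm} shows that $\Xi^{-1}$ and $e^{\pm\theta R'/2}\Xi e^{\mp\theta R'/2}$ have norms at most $e^{C\sqrt sV}$. So $\Xi$ can be deleted from $\varphi(\pm\theta)$ at a cost of $C\sqrt sV$. Lemma \ref{lgt} and \eqref{efirst} for $k$ copies now give $\varphi(\pm\theta)\leq2\varepsilon'\theta V$, when first $\theta$ and then $s$ is taken small. Since $\varphi$ is convex and $\varphi(0)=0$, it follows that $|\varphi(s)|\leq2\varepsilon'sV$. This proves \eqref{emom} if $\varepsilon'=\varepsilon/15r$.

By \eqref{emom}, the event that some $|\zeta_i|$ exceeds $e^{3n}$ has probability at most $re^{-5n}$. By the Cauchy--Schwarz inequality this event contributes at most $\sqrt r\,e^{-2n}$ to $\E\prod_i\zeta_i$, which is at least $e^{-n}$. For large $L$ there is therefore a $\xi$ with $|\zeta_i|\leq e^{3n}$ for all $i$ and $\prod_i|\zeta_i|\geq\frac12e^{-n}$. For this $\xi$ we also have $|\zeta_i|\geq e^{-3rn}$ for all $i$.
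\end{proof}

\section{Pure faces of the simplex}

We now combine the last two sections to compare different equilibrium states. The comparison works on faces where the spins have a definite value.

\begin{defn}
A face $F(B)$ is \emph{pure} if there are vectors $m_0,m_1\in\R^3$ such that all the operators $S^a_{x,j}-m^a_j$ are null on $F(B)$.
\end{defn}

All states in a pure face have the same magnetisation $m_0$, and the spin rotations map pure faces to pure faces.

\begin{prop}\label{ppure}
If $A$ is $\ell$-admissible and $b\cdot\ell>0$, then $F(A+N(b))$ is pure. Its magnetisation depends continuously on $b$.
\end{prop}

\begin{proof}
Set $B=A+N(b)$. A translation by one lattice step followed by time reversal preserves $H$, $B$ and the entropy, and it maps each $S_{x,j}$ to the staggered spin at the translated site. By averaging we find an $\omega\in F(B)$ for which $m_j=\omega(S_{x,j})$ does not depend on $x$.

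Let $B_h=\sum h_{x,j}\cdot S_{x,j}$ be a field of small size $\kappa$. Apply Proposition \ref{pcharge} with $G_x=0$ and $\varepsilon\leq\frac12$ to the five fields $N(\ell)$, $2N(\ell)$, $N(b)$ and $N(b)\pm B_h$. The first two show that Lemma \ref{lbound} applies to $X$. Put $B'=A_0+A_1+N(b)$ and
$$
\psi(h)=(sV)^{-1}\log\big(\tr e^{-H+s(B'+B_h)}/Z\big).
$$
Lemma \ref{lbound} and \eqref{ekick} give
$$
\psi(h)+\psi(-h)-2\psi(0)\leq C\kappa^2+4\varepsilon+o(1),
$$
where $C$ does not depend on $\varepsilon$ or $\kappa$. We bound $\psi(0)$ from above by \eqref{efirst}, and $\psi(-h)$ from below by \eqref{etrial} with the state $\omega$. The result is
$$
\psi(h)-V^{-1}\sum_{x,j}h_{x,j}\cdot m_j\leq\Phi(B)+C\kappa^2+7\varepsilon+o(1).
$$
If $\nu\in\Delta_2$ has its first marginal in $F(B)$, Lemma \ref{ladapt} applied to $B'$ therefore gives
$$
c_Y\kappa\,\big|\nu\big((S^a_{x,j}-m^a_j)\otimes Y\big)\big|\leq C\kappa^2+8\varepsilon .
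$$
Letting $\varepsilon\to0$ and then $\kappa\to0$ proves that $F(B)$ is pure. Continuity follows because a limit of maximisers is a maximiser.
\end{proof}

The next Lemma estimates $Z_g$ for typical signs. The combination of a second moment with concentration is a standard device in the theory of spin glasses, see \cite{Ta}.

\begin{lemma}\label{lquench}
Let $F$ be a pure face, and let $\bar G$ be the value of $G_x$ on $F$. Let $A_0$, $A_1$ and $B$ be potentials, set $W=A_0+A_1+B+\frac12\sum_xG_x^2$, and let $\varepsilon>0$. For small $s$ and independent uniform signs $g$, the probability that
$$
\max_{\omega\in F}\omega(W)-\tfrac12\bar G^2-\varepsilon\leq\frac1{sV}\log\frac{Z_g(B)}Z\leq\Phi(W)+\varepsilon
$$
tends to $1$ as $L\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{ekick} and \eqref{efirst} we have $\E Z_g(B)=Ze^{sV(\Phi(W)+o(1))}$, so the upper bound follows from Markov's inequality.

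Replacing $G_x$ by $G_x-\bar G$ changes $\log Z_g(B)$ by $\sqrt s\,\bar G\sum_xg_x$, which is of order $\sqrt V$ in probability, and it lowers $\omega(W)$ by $\frac12\bar G^2$ on $F$. For the lower bound we can therefore assume that $G_x$ is null on $F$. Write $F=F(B_0)$. Let $Z_{g,r}$ be obtained from \eqref{ezg} by replacing $e^{sB}$ with $e^{sB/2}e^{srB_0}e^{sB/2}$, and put $W_r=W+rB_0$. As before,
$$
\E Z_{g,r}=Ze^{sV(\Phi(W_r)+o(1))},\qquad\E Z_{g,r}^2=Z^2e^{sV(\Phi_r+o(1))},
$$
where
$$
\Phi_r=\max_{\nu\in\Delta_2}\nu\Big(W_r\otimes1+1\otimes W_r+\sum_xG_x\otimes G_x\Big).
$$
Since $G_x$ is null on $F$, \eqref{eface} for one and for two copies shows that $\Phi_r-2\Phi(W_r)\to0$ as $r\to\infty$. Given $\theta>0$, the Paley--Zygmund inequality thus shows for large $r$ and small $s$ that $Z_{g,r}\geq\frac12\E Z_{g,r}$ with probability at least $e^{-\theta sV}$.

We can write $Z_{g,r}=\tr(e^{-H+sA_0}\Xi^*\Xi)$ with a word $\Xi$. For $g\in[-1,1]^\Lambda$ and small $s$, \eqref{ecomm} gives $\|(\partial_{g_x}\Xi)\Xi^{-1}\|\leq C\sqrt s$, where $C$ depends only on $G_x$. So one sign changes $\log Z_{g,r}$ by at most $4C\sqrt s$. By the bounded differences inequality \cite{Mc}, $\log Z_{g,r}$ deviates from its mean by more than $\varepsilon sV/10$ with probability at most $2e^{-c\varepsilon^2sV}$, where $c>0$ does not depend on $r$. Choose $\theta<c\varepsilon^2$, and set $\psi(r)=(sV)^{-1}\log(Z_{g,r}/Z)$. With probability tending to $1$ we then have
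$$
\psi(r)\geq\Phi(W_r)-\varepsilon/4,\qquad\psi(2r)\leq\Phi(W_{2r})+\varepsilon/4,
$$
the second by Markov's inequality. The function $\psi$ is convex, so $\psi(0)\geq2\psi(r)-\psi(2r)$. By \eqref{eface} this is at least $\max_F\omega(W)-\varepsilon$ when $r$ is large.
\end{proof}

\begin{thm}\label{tkey}
Let $\ell$, $u$ and $v$ be unit vectors with $u\perp\ell$ and $v\cdot\ell>0$. Let $W=\vartheta Q(u)+A$, where $\vartheta\in\R$ and $A$ is $\ell$-admissible. Assume that there is a constant $W_0$ with
$$
\Phi\big(W+zN(v)\big)=W_0+zM\qquad\text{for all large }z .
$$
Then $\omega(W)\leq W_0$ for every $\omega$ that lies in a pure face and has $u\cdot m(\omega)=M\,u\cdot v$.
\end{thm}

\begin{proof}
The face $F_0=F(N(v))$ is pure with magnetisation $Mv$, and $W_0$ is the maximum of $W$ on $F_0$ by \eqref{eface}. Let $F$ be a pure face containing $\omega$. Fix $0<\varepsilon\leq\frac12$ and a finite set $I$ of positive rationals. For a large $\rho$ set
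$$
G_x=\rho\,\big(u\cdot S_{x,0}-M\,u\cdot v\big)+\rho^{-1}\vartheta\,u\cdot S_{x,1}.
$$
On both $F_0$ and $F$ we have $|\bar G|\leq|\vartheta|/\rho$. Since $(u\cdot S_{x,0})^2=1-D_x$, the potential
$$
A'=W-\frac12\sum_xG_x^2+\frac{\vartheta^2}{2\rho^2}\sum_x(u\cdot S_{x,1})^2
$$
is $\ell$-admissible. Take $\rho$ with $\vartheta^2\leq\varepsilon\rho^2$. We apply Proposition \ref{pcharge} to $A'$ and the fields $N(\ell)$, $2N(\ell)$ and $zN(v)$, $z\in I$. We use signs $g$ for which the bounds of Lemma \ref{lquench} hold for both faces and for all $B=zN(v)$, $z\in I$. This gives an $X\in\mathcal S_\ell$ such that
$$
f(z)=(sV)^{-1}\log\big(\tr(Xe^{szN(v)})/Z\big)
$$
satisfies, for all $z\in I$,
\begin{equation}\label{esand}
\max\big\{W_0+zM,\ \omega(W)+z\,v\cdot m(\omega)\big\}-4\varepsilon\leq\re f(z)\leq\Phi\big(W+zN(v)\big)+4\varepsilon .
\end{equation}

The function $f$ is holomorphic in $\Omega=\{z\mid zN(v)\in\mathcal T\}$. This is an open sector around $]0,\infty[$ which is symmetric under conjugation and depends only on $v\cdot\ell$. By Lemma \ref{lbound}, $f''$ is bounded on each compact subset of $\Omega$ by a constant that is independent of all our choices. Now let $\varepsilon\to0$ while $I$ exhausts the positive rationals. The functions $\frac12\big(f(z)+\overline{f(\bar z)}\big)$ are bounded at two points, so they form a normal family. By \eqref{esand} a limit function equals $W_0+zM$ for all large rational $z$, and hence on all of $\Omega$. Using \eqref{esand} once more we get $\omega(W)+z\,v\cdot m(\omega)\leq W_0+zM$ for all rational $z>0$. Letting $z\to0$ finishes the proof.
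\end{proof}

\section{Correlation inequalities}

To use Theorem \ref{tkey} we need some information about the states of nearly maximal magnetisation, and we collect it in this section. Throughout, $T$ is either $K$ or $D$, $|\tau|\leq1$, and $\langle\cdot\rangle$ is the Gibbs state of
$$
H'=H-s\big(N(e_1)+\tau T\big).
$$
Let $(B;B)=\partial_\theta^2\log\tr e^{-H'+\theta B}|_{\theta=0}$ be the truncated Duhamel function. Lemma \ref{lbound} with $\ell=e_1$ gives
\begin{equation}\label{eduh}
(B;B)\leq CV/s\qquad\text{for }B=K\text{ and for }B=\sum_xS^a_{x,j}.
\end{equation}
For $i=(x,j)$ we put $a_i=\frac12(S^2_i+\sqrt{-1}\,S^3_i)$. These operators commute with each other and have square zero. The spin rotations about $e_1$ fix $H'$ and multiply all the $a_i$ by a common phase.

\begin{lemma}\label{lcap}
Let $o_1,\dots,o_{2k}$ consist of $k$ operators of the form $a_i$ and $k$ of the form $a_i^*$, in any order, and let $I_+$ and $I_-$ be the two sets of positions. Let $\theta_l\geq0$ have sum $1$, and for $I\subseteq\{1,\dots,2k\}$ set
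$$
[I]=\tr\Big(\prod_{l=1}^{2k}o_l^{1_I(l)}e^{-\theta_lH'}\Big)\Big/\tr e^{-H'} .
$$
Then $0\leq[I]\leq1$, and for all positive numbers $y_{l'}$, $l'\in I_-$,
$$
[I_+\cup I_-]\prod_{l'\in I_-}y_{l'}\leq\prod_{l\in I_+}\sum_{l'\in I_-}[\{l,l'\}]\,y_{l'} .
$$
\end{lemma}

\begin{proof}
H\"older's inequality gives $|[I]|\leq1$. Take $\ell=e_2$. Then $J\hat o_l$ is positive semidefinite, so $1+zo_l=e^{zo_l}\in\mathcal S_\ell$ for $\re z\geq0$. Also $e^{-\theta_lH'}\in\mathcal S_\ell$. By Theorem \ref{tly} and Hurwitz's theorem, the polynomial $\sum_I[I]\prod_{l\in I}z_l$ has no zeros with all $\re z_l>0$.

Only sets with $|I\cap I_+|=|I\cap I_-|$ contribute to this polynomial. Replacing $z_{l'}$ by $1/z_{l'}$ for $l'\in I_-$ and clearing denominators therefore gives a homogeneous polynomial with the same property. The coefficients of such a polynomial have a common phase, by Theorem 6.1 in \cite{COSW}. Since $[\emptyset]=1$, they are non-negative. By homogeneity the polynomial is real stable, i.e.\ it has no zeros with all variables in the upper half-plane.

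Fix $z_{l'}=1/y_{l'}$ for $l'\in I_-$, and call the resulting polynomial $P$. Every derivative $P'$ of $P$ is multi-affine and real stable or zero, so $P'\,\partial_l\partial_{l''}P'\leq\partial_lP'\,\partial_{l''}P'$ at real points, by Theorem 5.6 in \cite{Br}. If $[I_+\cup I_-]>0$, then at positive points $\partial_l\partial_IP/\partial_IP$ decreases when $I$ grows. Hence $\partial_{I_+}P/P\leq\prod_{l}\partial_lP/P$, and letting the variables tend to $0$ gives the inequality.
\end{proof}

\begin{prop}\label{pconst}
The potentials $K$ and $D$ are constant on $F(N(e_1))$.
\end{prop}

\begin{proof}
It suffices to prove that $(T;T)\leq CV/s$ uniformly in $\tau$. Indeed, by \eqref{efirst} the function $\tau\mapsto\Phi(N(e_1)+\tau T)$ is then a limit of convex functions with bounded second derivatives. So it is differentiable at $0$, which by \eqref{eface} is the claim.

For $T=K$ the bound is \eqref{eduh}. For $T=D$ write $a_x=a_{x,0}$, so that $1-D_x=a_xa_x^*+a_x^*a_x$. Let $A$ be one of these two products at $x$, and $B$ one of them at $y$. For $0\leq\theta\leq1$ put $\Gamma=\langle a_x(\theta)a_y^*\rangle$ and $\Gamma'=\langle a_x^*(\theta)a_y\rangle$, where the evolution is that of $H'$. Optimising over the $y_{l'}$ in Lemma \ref{lcap} with $k=2$ gives
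$$
\langle A(\theta)B\rangle\leq\Big(\sqrt{\langle A\rangle\langle B\rangle}+\sqrt{\Gamma\Gamma'}\Big)^2\leq\langle A\rangle\langle B\rangle+2(\Gamma+\Gamma').
$$
Summing over $x$ and $y$ and integrating over $\theta$ bounds $(D;D)$ by a multiple of $(N(e_2);N(e_2))+(N(e_3);N(e_3))$, and \eqref{eduh} applies.
\end{proof}

\begin{prop}\label{pquad}
For all large $z$ we have $\Phi\big(Q(e_2)-Q(e_3)+zN(e_1)\big)=zM$.
\end{prop}

\begin{proof}
The inequality $\geq$ follows by averaging a state in $F(N(e_1))$ over the rotations about $e_1$. It suffices to prove $\leq$ for one $z$. Take $\tau=0$ and consider $\Gamma_{ii'}=\langle a_ia_{i'}^*\rangle$. This matrix is positive semidefinite, and by Lemma \ref{lcap} its entries lie in $[0,1]$. We first show that
\begin{equation}\label{egamma}
\|\Gamma\|\leq C/s,\qquad\tr\Gamma^2=o(1)V/s .
\end{equation}
For self-adjoint $B$ with $\langle B\rangle=0$ one has $\langle B^2\rangle\leq(B;B)+\frac1{12}\langle[B,[H',B]]\rangle$, see \cite{DLS}. So \eqref{eduh} gives $\sum_{i,i'}\Gamma_{ii'}\leq CV/s$. By periodicity every row sum is at most $C/s$, which proves the first bound.

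The second bound follows from this if the largest entry of $\Gamma$ at distance at least $n$ tends to $0$ when $L\to\infty$, $s\to0$ and $n\to\infty$ in that order. Assume for contradiction that it does not. Then there is a sequence of Gibbs states, converging to an element of $F(N(e_1))$, and there are displacements $y\in2\Z^d$ of diverging length in the torus, such that some entry of $\Gamma$ between a neighbourhood of $0$ and a neighbourhood of $y$ stays bounded away from $0$. Along a subsequence, the joint states seen from $0$ and from $y$ converge to a periodic state $\nu$ of two copies.

For a cube $Y$ of even side, the even translates of $Y\cup(Y+y)$ cover each site of $\Lambda$ equally often. By strong subadditivity \cite{AM}, the entropy in $Y\cup(Y+y)$ is at least $2|Y|/V$ times the total entropy. The entropy minus $\langle H\rangle$, per site, tends to $p(t,U)$, so it follows that $\nu\in\Delta_2$. The marginals of $\nu$ lie in $F(N(e_1))$. This face is pure, and by symmetry its vectors $m_0$ and $m_1$ are parallel to $e_1$. Hence $\nu(a_i\otimes a^*_{i'})=0$ for all $i,i'$. This contradiction proves \eqref{egamma}.

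Gurvits' form of the van der Waerden inequality \cite{Gu} states that a non-negative $k\times k$ matrix $\Gamma'$ satisfies
$$
\inf_{y_{l'}>0}\ \prod_l\Big(\sum_{l'}\Gamma'_{ll'}y_{l'}\Big)\Big/\prod_{l'}y_{l'}\leq e^k\operatorname{per}\Gamma' .
$$
Let $\zeta$ be the centred, circularly symmetric complex Gaussian vector with covariance $e\Gamma$. Lemma \ref{lcap} and Wick's formula now give
$$
0\leq\Big\langle\prod_{i\in I}a_i\prod_{i\in I'}a_i^*\Big\rangle\leq\E\prod_{i\in I}\zeta_i\prod_{i\in I'}\overline{\zeta_i}.
$$
Set $P=\sum_xa_{x,0}a_{x,1}$. All moments of $\zeta$ are non-negative, so for a small constant $c>0$
$$
\big\langle e^{csP}e^{csP^*}\big\rangle\leq\E\exp\Big(2cs\re\sum_x\zeta_{x,0}\zeta_{x,1}\Big)\leq\exp\big(Cs^2\tr\Gamma^2\big)=e^{o(1)sV}.
$$
The second inequality holds because the exponent is a traceless quadratic form in standard Gaussians, with operator norm at most $Ccs\|\Gamma\|\leq\frac14$ and squared Hilbert--Schmidt norm at most $Cs^2\tr\Gamma^2$. By \eqref{ekick} and \eqref{efirst} we conclude that $\Phi(N(e_1)+c(P+P^*))\leq M$. Since $P+P^*=\frac12(Q(e_2)-Q(e_3))$, this proves the Proposition.
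\end{proof}

\begin{prop}\label{pq}
Let $\omega$ be a limit point of the Gibbs states of $H'$ with $m(\omega)\neq0$. Then $\omega(Q(e_1))>\omega(Q(e_2))$.
\end{prop}

\begin{proof}
We use the cone $\mathcal C$ of Section \ref{ssrp}. It contains $e^{-\theta H'}$ for $\theta\geq0$, and it contains $b_{x,j}=\frac12(S^1_{x,j}+iS^2_{x,j})$. The number $\omega(Q(e_1)-Q(e_2))$ is four times the mean over $x$ of the non-negative numbers $\omega(b_{x,0}b_{x,1})$. Assume for contradiction that $\omega(B)=0$, where $B=b_{0,0}b_{0,1}$.

For a finite set $Y\subseteq\Z^d$ consider the entire functions
$$
\varphi(z)=\tr\Big(B\,e^{-H'+z\sum_{y\in Y}(1-D_y)}\Big)\Big/\tr e^{-H'}.
$$
For small $s$ their Taylor coefficients at $z=-U/4$ are non-negative, and $|\varphi(z)|\leq e^{|Y||z|}$ for real $z$. So they are locally uniformly bounded. Along the sequence that defines $\omega$ we have $\varphi(0)\to0$. Hence $\varphi\to0$ on the disc $|z+U/4|\leq U/4$, and by Vitali's theorem all derivatives at $0$ tend to $0$.

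Now $1-D_y$ is the average of $e^{i\phi\eta^3_{y,0}}\in\mathcal C$ over $\phi\in[0,2\pi]$. By Duhamel's formula the derivatives at $0$ are thus sums of integrals of non-negative functions of the angles and the ordered times. When all times are close to that of $B$, these functions converge to expectations in $\omega$. So for operators $O_l=e^{i\phi_l\eta^3_{y_l,0}}$ and small times $\theta_1>\dots>\theta_j>0>\theta_{j+1}>\dots>\theta_k$ we get
$$
\omega\big(O_1(\theta_1)\cdots O_j(\theta_j)\,B\,O_{j+1}(\theta_{j+1})\cdots O_k(\theta_k)\big)=0 .
$$
Differentiating in the angles and the times shows that $\omega(OBO')=0$ for all $O,O'$ in the unital algebra generated by the operators $n_y$ and $[H,n_y]$.

Taking commutators, we see that this algebra contains $\sum_\sigma c^*_{y\sigma}c_{y'\sigma}$, first for neighbours and then for all $y,y'$. It therefore contains the unitaries that implement a spin-independent change of finitely many orbitals. For $y\neq y'$ one of them conjugates $B$ into $\pm b_{y,0}b_{y',0}$, and $b_{y,0}^2=0$. Hence $\omega(\bar b^{\,2})=0$ when $\bar b$ is the average of the $b_{y,0}$ over a cube. On the other hand, the ergodic components of $\omega$ lie in the pure face $F(N(e_1)+\tau T)$, whose magnetisation is parallel to $e_1$. So $\omega(\bar b^{\,2})\to\frac14|m(\omega)|^2\neq0$ as the cube grows, a contradiction.
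\end{proof}

\section{Differentiability of the pressure}

We will now apply Theorem \ref{tkey} three times. The first two applications use the action of the spin rotations on $\Delta$, and we begin by showing that on a pure face $Q$ is symmetric about the magnetisation.

\begin{lemma}\label{laxial}
Assume that $\omega$ lies in a pure face and that $m=m(\omega)\neq0$. Then there is a number $q(\omega)\geq0$ such that for all unit vectors $u$
$$
\omega\big(Q(u)-\tfrac13E\big)=q(\omega)\Big(\frac{(u\cdot m)^2}{|m|^2}-\frac13\Big).
$$
\end{lemma}

\begin{proof}
We have $Q(e_2)-Q(e_3)=2Q(e_2)+(Q(e_1)-E)$, and $Q(e_1)-E$ is $e_1$-admissible. By Proposition \ref{pquad}, Theorem \ref{tkey} applies with $\ell=v=e_1$, $u=e_2$ and $W_0=0$. Using it for all rotations of $\omega$, we get $\omega(Q(u))\leq\omega(Q(u'))$ for every orthonormal pair $u,u'$ with $u\perp m$.

It follows that the quadratic form $u\mapsto\omega(Q(u))$ has a constant value on the unit circle in $m^\perp$, and that this value is its minimum on the unit sphere. On the sphere the form is therefore a constant plus a non-negative multiple of $(u\cdot m)^2$. Its trace is $\omega(E)$, which gives the formula.
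\end{proof}

\begin{prop}\label{pmax}
Assume that $M>0$ and that $\omega$ lies in a pure face. If $|m(\omega)|\geq M/\sqrt3$ and $q(\omega)>0$, then $|m(\omega)|=M$.
\end{prop}

\begin{proof}
The potential $A=Q(e_1)-\frac13E$ is $e_1$-admissible. Consider the vectors $b=R(\cos\phi,\sin\phi,0)$ with $0\leq\phi\leq\pi/3$. By Proposition \ref{ppure} the face $F(A+N(b))$ is pure, and its magnetisation $m$ depends continuously on $\phi$. Since $b\cdot m\geq RM-C$ and $|m|\leq M$, the vector $m$ is uniformly close to $Mb/R$ when $R$ is large. So we can choose $b$ such that $v=m/|m|$ satisfies $v\cdot e_1=1/\sqrt3$ and $b\cdot v>0$. By Lemma \ref{laxial} we then have $\Phi(A+N(b))=|m|\,b\cdot v$.

For every unit vector $v'$ with $v'\cdot e_1=1/\sqrt3$, the same Lemma shows that $A$ vanishes on the pure face $F(N(v'))$. Hence $M\,b\cdot v'\leq|m|\,b\cdot v$. It follows that $|m|=M$ and that $v$ maximises $b\cdot v'$ among these $v'$. So $b=\kappa e_1+z_0v$ for some real $\kappa$ and $z_0$. Put $W=A+\kappa N(e_1)$. The maximum of $W+z_0N(v)$ on $\Delta$ is attained on $F(N(v))$, and therefore
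$$
\Phi\big(W+zN(v)\big)=\kappa M/\sqrt3+zM\qquad\text{for all }z\geq z_0 .
$$

We now change the axis of the Lee--Yang theorem. Let $\ell$ be the unit vector along the projection of $v$ onto $e_1^\perp$, and let $u=e_1$. Then $W-Q(u)=\kappa N(e_1)-\frac13E$ is $\ell$-admissible, so Theorem \ref{tkey} applies. Rotate $\omega$ so that $e_1\cdot m(\omega)=M/\sqrt3$. The Theorem gives $\omega(A)\leq0$, which by Lemma \ref{laxial} reads
$$
\frac{q(\omega)}3\Big(\frac{M^2}{|m(\omega)|^2}-1\Big)\leq0 .
$$
Hence $|m(\omega)|=M$.
\end{proof}

\begin{thm}\label{tmain}
Let $d\geq1$. For all $t,U>0$ the potentials $K$ and $D$ are constant on the simplex $\Delta$ of equilibrium states. The pressure $p(t,U)$ of the half-filled Hubbard model on $\Z^d$ is continuously differentiable on $]0,\infty[^2$.
\end{thm}

\begin{proof}
Let $T$ be $K$ or $D$, and let $T_0$ be its value on $F(N(e_1))$, cf.\ Proposition \ref{pconst}. Let $|\tau|$ be small, and let $\omega$ be a limit point of the Gibbs states of $H-s(N(e_1)+\tau T)$. Then $\omega$ lies in the pure face $F(N(e_1)+\tau T)$. Its magnetisation is parallel to $e_1$, and $e_1\cdot m(\omega)\geq M-C|\tau|$.

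If $M>0$, then $q(\omega)>0$ by Proposition \ref{pq}, and Proposition \ref{pmax} gives $m(\omega)=Me_1$. If $M=0$ the same conclusion is trivial. So $\omega\in F(N(e_1))$ and
$$
\Phi\big(N(e_1)+\tau T\big)=M+\tau T_0\qquad\text{for small }|\tau| .
$$
This means that Theorem \ref{tkey} applies to $W=\pm T$ and $W_0=\pm T_0$, with $\ell=v=e_1$ and $u=e_2$. For every $z>0$ the face $F(\pm T+zN(e_1))$ is pure with magnetisation parallel to $e_1$, so we obtain
$$
\Phi\big(\pm T+zN(e_1)\big)\leq\pm T_0+zM .
$$
Letting $z\to0$ gives $\Phi(\pm T)\leq\pm T_0$, so $T$ is constant on $\Delta$. By \eqref{efirst} both partial derivatives of $p$ exist at every point. Since $p$ is convex, it is continuously differentiable.
\end{proof}

\begin{cor}
Let $d\geq1$ and $t>0$.
\begin{enumerate}
\item The free energy $-\beta^{-1}p(\beta t,\beta U)$ is continuously differentiable in $(\beta,U)$ for $\beta>0$ and $U\neq0$.
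\item For $U>0$ the mean energy, the mean entropy and the mean double occupancy are the same in all equilibrium states of any period, and they are continuous functions of $(\beta,U)$.
\end{enumerate}
\end{cor}

\begin{proof}
The transformation $c_{x\downarrow}\mapsto\epsilon_{x,0}c^*_{x\downarrow}$ fixes $K$ and takes $D_x$ to $1-D_x$. So $p(t,-U)=p(t,U)+U/2$, and (1) follows from Theorem \ref{tmain}. For (2), averaging over translations does not change the mean values, so it suffices to consider states in $\Delta$. On $\Delta$ we have $\omega(K)=\partial_tp$ and $\omega(D)=-2\partial_Up$, and the entropy is $p+\omega(H)$. Finally $n_{x\uparrow}n_{x\downarrow}=\frac12(D_x+\eta^3_{x,0})$, and $\omega(\eta^3_{x,0})=0$ by Lemma \ref{lnull}.
\end{proof}

\begin{obs}
Theorem \ref{tmain} does not contradict the first-order Mott transition described in \cite{GKKR}, which is found after restricting to paramagnetic solutions or after frustrating the hopping. It shows that no such jump occurs among the true equilibrium states on $\Z^d$, in agreement with the crossover reported in \cite{PZ}. The bipartite structure enters our proof through Section \ref{ssrp} and Theorem \ref{tly}.
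\end{obs}

\begin{remark}
The argument makes no assumption on $M$, and it does not decide for which parameters $M>0$. It also leaves open whether $M$ is continuous at the N\'eel temperature, and whether the spin rotations act transitively on the extremal points of $\Delta$. Away from half filling we make no claim.
\end{remark}

\end{document}
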